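# Honest Wald inference for the optimal value and other possibly non-differentiable parameters: existence and an attainable efficiency bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** Wald intervals for the mean outcome under an optimal treatment rule can be valid where this parameter is not pathwise differentiable. They can also fail to exist for parameters that are. We give a necessary and sufficient condition for the existence of uniformly valid root-$n$ Wald intervals, for any bounded parameter in any dominated i.i.d. model. We also find their smallest standard error: it is $1/\sqrt{2\pi}$ times the slope of the parameter with respect to the total variation distance between mixtures of sampling distributions. A single estimator attains the local version of this bound at every law. No estimator with a uniform limit distribution, normal or not, is more concentrated, and no test with a uniform limiting power curve is more powerful. It follows that online one-step estimation is possible whenever any uniformly valid Wald procedure is, and that its dependence on the order of the data can be removed at no cost. For the optimal value at an exceptional law, we show that the bound can equal the semiparametric information bound, be finite and strictly larger, or be infinite.

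## 1. Introduction

The optimal value is the mean outcome that a population would experience under the best individualized treatment rule. Inference for it is delicate at exceptional laws, under which treatment has no effect on part of the population [Robins (2004)]. Luedtke and van der Laan (2016) proved that, apart from a degenerate case, the optimal value is not pathwise differentiable at such laws in the nonparametric model. Regular estimators then fail to exist [Hirano and Porter (2012)]. Luedtke and van der Laan nonetheless obtained root-$n$ Wald confidence intervals (CIs) from an online one-step estimator, provided that the rule and the nuisance functions are learned quickly enough. They asked whether its dependence on the order of the observations can be removed.

Other constructions have followed. Shi, Lu and Song (2020) use subsample aggregation, and Whitehouse, Chen, Austern and Syrgkanis (2025) use softmax smoothing. Xu and Guo (2025) use adaptive smoothing and prove optimality within a class of asymptotically linear estimators. Each of these works gives sufficient conditions for one method. Two prior questions remain. Under which assumptions does *any* Wald interval exist, and how short can it be?

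Classical efficiency theory [van der Vaart (1991); Bickel et al. (1993)] does not answer these questions, even for differentiable parameters. Ritov and Bickel (1990) showed that the information bound can be finite although no estimator converges at a polynomial rate. Klaassen (1987) characterized asymptotically linear estimation, but in terms of the existence of suitable estimators of the influence function. Donoho and Liu (1991) and Polyanskiy and Wu (2019) characterized rates of convergence through testing and convex duality. Their results do not determine limit laws or asymptotic variances.

In this work we answer both questions for intervals that are honest, meaning asymptotically valid uniformly over the model. We assume no differentiability, tangent space, convexity or smoothness. Deterministic paths through the model are replaced by pairs of priors, and Fisher information is replaced by total variation distance. The resulting lower bound is easy to prove. Our main result is that it is always attained, with the exact constant.

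Several ingredients come from earlier work. The use of duality to produce nearly unbiased statistics goes back to Barankin (1949). Minsker (2022) showed that using all subsamples removes the factor $\pi/2$ from the variance of the median of means. We obtain the same gain for an arbitrary test. To do so we combine a version of the level-one inequality behind the "$2/\pi$ theorem" of Khot, Kindler, Mossel and O'Donnell (2007) with an average over widely separated subsample sizes.

### Organization of article

Section 2 sets up the problem and Section 3 states the characterization. Section 4 explains the idea of the construction. Section 5 gives the estimator and its optimality properties. Section 6 examines the conditions and evaluates the bound for the optimal value. Section 7 discusses limitations. Proofs are in the Appendix.

## 2. Problem formulation

We observe $O_1,\dots,O_n$ i.i.d. from $P\in\mathcal M$ and wish to estimate $\Psi(P)\in\mathbb R$. Our only standing assumptions are that the sample space is standard Borel, that $\mathcal M$ is dominated by a $\sigma$-finite measure $\mu$, and that $\Psi$ is bounded. Every submodel inherits these assumptions.

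In the leading example, $O=(W,A,Y)$ consists of covariates, a binary treatment and a bounded outcome, and
$$\Psi(P)=E_P\max_a\bar Q(a,W),\qquad \bar Q(a,w)=E_P[Y\mid A=a,W=w].$$
The blip function is $\bar Q_b=\bar Q(1,\cdot)-\bar Q(0,\cdot)$. Optimal values with several treatments, several time points or restricted classes of rules are equally covered.

Write $Pf=\int f\,dP$, $\|f\|_P^2=Pf^2$ and $\mathbb G_nf=n^{-1/2}\sum_i\{f(O_i)-Pf\}$. The symbols $o_u$ and $O_u$ denote stochastic orders that hold uniformly over the model. Let $\Phi$ and $\varphi$ be the standard normal distribution function and density. Put $I(u)=\varphi(\Phi^{-1}(u))$ on $(0,1)$ and $I(u)=0$ elsewhere. Then $I$ is uniformly continuous and $I\le1/\sqrt{2\pi}$.

Statistics may be randomized. A *test* is a statistic with values in $[0,1]$. A statistic is *symmetric* if it is nonrandomized and invariant under permutations of the data.

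**Definition 1.** An *honest Wald procedure* is a sequence $(T_n,\hat\sigma_n)$, with $\hat\sigma_n$ taking values in a fixed compact subset of $(0,\infty)$, such that
$$\sup_{P\in\mathcal M}\sup_z\Big|\Pr_P\Big(\frac{\sqrt n\{T_n-\Psi(P)\}}{\hat\sigma_n}\le z\Big)-\Phi(z)\Big|\to0. \tag{1}$$

As in Luedtke and van der Laan (2016), $\hat\sigma_n$ may remain random in the limit.

**Definition 2.** A symmetric estimator $T_n$ is *linear* if there are functions $D_{n,P}$, and nonrandomized statistics $\hat D_{n,1},\dots,\hat D_{n,n}$ that are permuted along with the data, such that:

- **(L1)** $PD_{n,P}=0$, $\sup_P\|D_{n,P}\|_P=O(1)$ and $\sup_P\|D_{n,P}\|_\infty=o(\sqrt n)$.
- **(L2)** $\sqrt n\{T_n-\Psi(P)\}=\mathbb G_nD_{n,P}+o_u(1)$.
- **(L3)** $n^{-1}\sum_i\{\hat D_{n,i}-D_{n,P}(O_i)\}^2=o_u(1)$.

For a linear estimator, the law of $\sqrt n\{T_n-\Psi(P)\}$ approaches $N(0,\|D_{n,P}\|_P^2)$ uniformly, by (P2) in the Appendix. Chebyshev's inequality gives
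$$\hat\tau_n^2:=n^{-1}\sum_i\hat D_{n,i}^2=\|D_{n,P}\|_P^2+o_u(1).$$
Hence $T_n\pm z_{1-\alpha/2}\hat\tau_n/\sqrt n$ is an honest CI when the variances are bounded away from zero.

To handle small variances we use *padding*. Suppose $\|D_{n,P}\|_P\le v(P)+o(1)$ uniformly, where $v$ is bounded, bounded away from zero, and has a uniformly consistent estimator $\hat v$. Add $Z\{(\hat v^2-\hat\tau_n^2)_+/n\}^{1/2}$ to $T_n$, with $Z$ an independent standard normal variable. The result has the uniform limit $N(0,v(P)^2)$.

## 3. Necessary and sufficient conditions for honest Wald inference

A *prior* is a finitely supported probability measure $\lambda$ on $\mathcal M$. Define
$$\Psi(\lambda)=\int\Psi\,d\lambda,\qquad d_n(\lambda_0,\lambda_1)=\sup_B\Big|\int P^n(B)\,d(\lambda_1-\lambda_0)(P)\Big|.$$
A *slab* of half-width $b$ is a set
$$\mathcal S_n(\psi,b)=\{P\in\mathcal M:\sqrt n|\Psi(P)-\psi|\le b\}.$$
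Let
$$\Omega_n(b,\sigma)=\sup\Big[\sqrt n\{\Psi(\lambda_1)-\Psi(\lambda_0)\}-\sqrt{2\pi}\,\sigma\,d_n(\lambda_0,\lambda_1)\Big],$$
where the supremum is over pairs of priors supported on a common slab of half-width $b$. Our efficiency bound is
$$\sigma_*(\mathcal M)=\inf\Big\{\sigma>0:\ \limsup_n\Omega_n(b,\sigma)=o(b)\ \text{ as }b\downarrow0\Big\}, \tag{2}$$
with $\inf\emptyset=\infty$. Thus $\sqrt{2\pi}\,\sigma_*$ is the steepest slope of $\sqrt n\Psi$ against total variation, up to errors that are negligible relative to the width of the slab.

We use two conditions.

- **(A1)** There is a $K<\infty$ such that, for all large $n$, $d_n(\lambda_0,\lambda_1)\ge1/2$ whenever $\min_{\operatorname{supp}\lambda_1}\Psi-\max_{\operatorname{supp}\lambda_0}\Psi\ge K/\sqrt n$.
- **(A2)** $\sigma_*(\mathcal M)\le\sigma$.

**Theorem 1.** *For each $\sigma\in(0,\infty)$, the following are equivalent.*

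*(i) There is an honest Wald procedure with $\limsup_n\sup_PE_P\hat\sigma_n\le\sigma$.*

*(ii) Conditions (A1) and (A2) hold.*

*(iii) There is a linear estimator with $\limsup_n\sup_P\|D_{n,P}\|_P\le\sigma$.*

*(iv) There are functions $\hat S_m(\cdot)$, learned from $O_1,\dots,O_m$, with $\sup\hat S_m-\inf\hat S_m\le C\sqrt m$ for a constant $C$, such that*
$$P\hat S_m-\Psi(P)=o_u(m^{-1/2}),\qquad \|\hat S_m-P\hat S_m\|_P\le\sigma+o_u(1).$$

*When these hold, one may take $\hat\sigma_n=\sigma$ in (i).*

In particular, honest Wald inference is possible if and only if (A1) holds and $\sigma_*(\mathcal M)<\infty$.

Statement (iv) leads to the estimator $(n-\ell_n)^{-1}\sum_{j>\ell_n}\hat S_{\ell_n}(O_j)$. This is an online one-step estimator with a single training chunk. For the augmented inverse probability weighted (AIPW) score, $P\hat S_m-\Psi(P)$ consists of a doubly robust remainder and the regret of the estimated rule. These are the two terms controlled by conditions (C4) and (C5) of Luedtke and van der Laan (2016). Theorem 1 shows that this form of estimator is universal, although it does not assert that the score can always be taken to be an AIPW score.

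## 4. From tests to estimators

### 4.1. The challenge

The substance of Theorem 1 is that (ii) implies (iii). Total variation governs binary decisions, so (A2) yields only tests. By duality, there is a test $g$ based on $m$ observations whose power on a narrow slab is approximately
$$u+\frac{\sqrt m\{\Psi(P)-\psi\}}{\sqrt{2\pi}\,\sigma}.$$
Nothing else is known about $g$. If we average it over disjoint blocks of data and solve for $\Psi(P)$, the asymptotic variance is $2\pi\sigma^2\operatorname{Var}(g)$. This can be as large as $(\pi/2)\sigma^2$.

### 4.2. A thought experiment

The following argument is heuristic. Average $g$ over all subsamples of size $m\ll n$. Only the linear part of $g$ survives. Suppose that this part were Gaussian. A $[0,1]$-valued variable has covariance at most $1/\sqrt{2\pi}$ with a standard normal variable. The linear part would therefore have variance at most $1/(2\pi)$, and the estimator would have asymptotic variance at most $\sigma^2$.

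The linear part need not be Gaussian, because $g$ may react strongly to observations of probability about $1/m$. However, such contributions at widely separated values of $m$ are nearly orthogonal. Averaging over several subsample sizes removes them.

## 5. Estimation of and inference for $\Psi$

### 5.1. The estimator

Suppose that for every $m$, $b\in(0,1]$ and $\psi$ we have a test $g_{m,b,\psi}$ based on $m$ observations. By averaging, we may take it to be symmetric. We assume that there are functions $u_{m,b,\psi}$, $s_m$ and $v_m$ on $\mathcal M$ with the following properties. Suprema and uniformity refer to all $\psi$ and all $P\in\mathcal S_m(\psi,b)$.

- **(T1)** As $b\downarrow0$,
$$\limsup_m\ \sup\big|E_Pg_{m,b,\psi}-u_{m,b,\psi}(P)-s_m(P)\sqrt m\{\Psi(P)-\psi\}\big|=o(b).$$
- **(T2)** For some $s_0>0$, we have $s_0\le|s_m|\le1/s_0$ and $I(u_{m,b,\psi})\le|s_m|v_m$. For each fixed $b$, both $u_{m,b,\psi}(P)$ and $s_m(P)$ can be estimated from $m$ observations with error $o_u(1)$.

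Choose $H\ge1$ and integers $k_1<\dots<k_J$. For $j\le J$ and $z\in\mathbb Z$, set
$$m_j=\lfloor n/k_j\rfloor,\quad b_j=\frac{2H}{\sqrt{k_j}},\quad\psi_z=\frac{zH}{\sqrt n},\quad\omega_z(x)=\Big(1-\Big|\frac{\sqrt n\,x}{H}-z\Big|\Big)_+.$$
The weights $\omega_z$ sum to one. Let $U_{jz}$ be the average of $g_{m_j,b_j,\psi_z}$ over all subsamples of size $m_j$. Let $\hat u_{jz}$ and $\hat s_j$ be symmetrized versions of the corresponding estimators in (T2), with $\hat s_j$ reset to $s_0$ if it vanishes. Under (A1) there is a symmetric pilot estimator $\tilde T$ with $\sqrt n\{\tilde T-\Psi(P)\}=O_u(1)$; see Lemma 7. Our estimator is
$$T_n=\frac1J\sum_{j=1}^J\sum_{z\in\mathbb Z}\omega_z(\tilde T)\Big\{\psi_z+\frac{U_{jz}-\hat u_{jz}}{\hat s_j\sqrt{m_j}}\Big\}. \tag{3}$$

**Lemma 2.** *Under (A1), (T1) and (T2), one can choose $H$, $J$ and $k_1,\dots,k_J$, depending on $n$, so that (3) is linear and, uniformly in $P$,*
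$$\|D_{n,P}\|_P\le\sup_{m\ge\sqrt n}v_m(P)+o(1).$$

### 5.2. Asymptotic efficiency at every law

Call a bounded function $a:\mathcal M\to\mathbb R$ *estimable* if it has a uniformly consistent estimator. A *neighborhood* of $P$ is a set $\mathcal N=\{a>0\}$ that contains $P$, with $a$ estimable. This is in the spirit of Le Cam and Schwartz (1960).

An estimable function is a uniform limit of expectations of bounded statistics, so it is continuous in total variation. If $\mathcal M$ is compact in total variation, our neighborhoods generate the total variation topology, because they generate a weaker Hausdorff topology.

Define the local bound
$$\sigma_*(P)=\inf_{\mathcal N\ni P}\sigma_*(\mathcal N).$$

**Theorem 3.** *Assume (A1).*

*(a) Every honest Wald procedure satisfies, at every $P\in\mathcal M$,*
$$\inf_{\mathcal N\ni P}\limsup_n\sup_{Q\in\mathcal N}E_Q\hat\sigma_n\ge\sigma_*(P).$$

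*(b) If $\sigma_*(\mathcal M)<\infty$, there is a single linear estimator such that, at every $P\in\mathcal M$,*
$$\inf_{\mathcal N\ni P}\limsup_n\sup_{Q\in\mathcal N}\|D_{n,Q}\|_Q=\sigma_*(P).$$
*Moreover, for each $P_0$ and $\varepsilon>0$, some estimator has a uniform limit $N(0,v(P)^2)$ with $v(P_0)<\sigma_*(P_0)+\varepsilon$.*

*(c) If $\mathcal M$ is compact in total variation, then $\sigma_*(\mathcal M)=\sup_P\sigma_*(P)$. This is finite whenever every $\sigma_*(P)$ is finite.*

### 5.3. Comparison with other tests and estimators

The same bound applies to procedures that are not of Wald type. Say that $T_n$ has a *uniform limit law* if there is a tight family of distributions $F_P$ such that the bounded Lipschitz distance between $F_P$ and the law of $\sqrt n\{T_n-\Psi(P)\}$ tends to zero uniformly.

**Theorem 4.**

*(a) Assume (A1). Let $\phi_n(\psi)$ be tests that are jointly measurable in the data and $\psi$. Suppose there are left-continuous functions $\beta_P$ such that, for every $R<\infty$,*
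$$\sup_P\int_{-R}^R\big|E_P\phi_n(\Psi(P)-h/\sqrt n)-\beta_P(h)\big|\,dh\to0.$$
*If $\sigma_*(P)\in(0,\infty]$, then for all $h$ and $h'$,*
$$\beta_P(h')\le\Phi\Big(\Phi^{-1}(\beta_P(h))+\frac{|h'-h|}{\sigma_*(P)}\Big). \tag{4}$$

*(b) If some estimator has a uniform limit law $F_P$, then (A1) holds and $\sigma_*(\mathcal M)<\infty$. Furthermore, for every $P$ and all $0<\alpha<\alpha'<1$,*
$$F_P^{-1}(\alpha')-F_P^{-1}(\alpha)\ge\sigma_*(P)\{\Phi^{-1}(\alpha')-\Phi^{-1}(\alpha)\}. \tag{5}$$

With $h=0$, the right side of (4) is the power of the one-sided Wald test with standard error $\sigma_*(P)/\sqrt n$. Inequality (5) is a spread inequality; see Klaassen (2023) for the classical version. Here the normal law on the right belongs to an actual estimator, in the sense of Theorem 3. So whenever any estimator has a uniform limit law, there is an asymptotically normal estimator that is at least as concentrated.

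In this generality, (5) cannot be strengthened to a convolution theorem. Section A.9 gives a counterexample.

### 5.4. Removing the dependence on the order of the data

**Corollary 5.** *Given any honest Wald procedure, there is a linear, and hence permutation invariant, estimator such that*
$$\limsup_n\|D_{n,P}\|_P\le\limsup_nE_P\hat\sigma_n\qquad\text{for every }P\in\mathcal M.$$

This answers the question of Luedtke and van der Laan (2016) on every model where their procedure satisfies Definition 1. It places no further condition on the learners and allows any number of time points.

### 5.5. Coverage at a fixed law

Many CIs for the optimal value are valid at each fixed law without being honest. These are characterized as well, provided the approximation error vanishes at some common rate, however slow.

**Corollary 6.** *For $\sigma\in(0,\infty)$, the following are equivalent.*

*(a) There are $c>0$, positive numbers $\varepsilon_n\to0$, and statistics $(T_n,\hat\sigma_n)$ with $c\le\hat\sigma_n\le\sigma$, such that at each $P$ the inner supremum in (1) is $O(\varepsilon_n)$. The implied constant may depend on $P$.*

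*(b) The model is the union of an increasing sequence of submodels, each satisfying (A1) and (A2).*

This explains how Wald inference can coexist with non-differentiability. For a maximum of two means, the $j$th submodel can consist of the laws under which the means are either equal or at least $1/j$ apart.

## 6. Discussion of the conditions of Theorem 1

### 6.1. Discussion of condition (A1)

This condition concerns only the rate. The following lemma is a version of the testing characterization of Donoho and Liu (1991). We include a proof for completeness.

**Lemma 7.** *Condition (A1) holds if and only if there is an estimator $\tilde T$ with $\sqrt n\{\tilde T-\Psi(P)\}=O_u(1)$. This estimator can be taken to be symmetric.*

### 6.2. Discussion of condition (A2)

Priors on two laws recover the information bound. Priors on three laws recover the obstruction of Hirano and Porter (2012).

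**Lemma 8.** *Let $t\mapsto P_t$ be a path in $\mathcal M$ that is differentiable in quadratic mean at $0$ with score $S\ne0$. Suppose that $t\mapsto\Psi(P_t)$ has finite one-sided derivatives $\dot\psi_+$ and $\dot\psi_-$ at $0$. If they are equal, then $\sigma_*(P_0)\ge|\dot\psi_+|/\|S\|_{P_0}$. If they differ, then $\sigma_*(P_0)=\infty$.*

### 6.3. The optimal value at an exceptional law

Larger priors detect obstructions that no path detects. Let $W$ be uniform on $[0,1]$, let $A$ be an independent fair coin, and let $Y$ be binary. Consider three nested models, none of which imposes smoothness on $\bar Q(0,\cdot)$.

- In $\mathcal M_1$, the blip function is a constant in $\{0\}\cup[1/4,1]$.
- In $\mathcal M_2$, it is any measurable function with values in $\{0\}\cup[1/4,1]$.
- In $\mathcal M_3$, either $\bar Q_b$ or $-\bar Q_b$ is such a function.

All three satisfy the margin assumption of Luedtke and van der Laan (2016) with every exponent. Let $P_0$ be the exceptional law with $\bar Q\equiv1/2$.

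**Theorem 9.** *In each of the three models, (A1) holds and the optimal value is pathwise differentiable at $P_0$, with canonical gradient $Y-1/2$ and information bound $1/4$. Nevertheless,*
$$\sigma_*(P_0)^2=\tfrac14\ \text{ in }\mathcal M_1,\qquad\sigma_*(P_0)^2=\tfrac12\ \text{ in }\mathcal M_2,\qquad\sigma_*(P_0)=\infty\ \text{ in }\mathcal M_3.$$

The information bound suggests pooling the two arms wherever treatment has no effect. This gain is available in $\mathcal M_1$. In $\mathcal M_2$, honest Wald inference is possible but the gain is lost. In $\mathcal M_3$, no honest Wald procedure exists.

## 7. Discussion and future work

We have characterized when honest root-$n$ Wald intervals exist, found their smallest standard error, and shown that it is attained at all laws simultaneously. One consequence is that, for this kind of inference, lower bounds based on two priors lose nothing, not even a constant factor.

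The results have three limitations. First, (2) is a variational formula, and evaluating it in a particular model may be difficult. Second, (3) is explicit once the tests are given, but in general the tests come from a minimax theorem and the tuning sequences from a diagonal argument. We make no claim about computation or finite-sample accuracy. Third, the theory concerns procedures with a limiting distribution or power curve. Conservative root-$n$ intervals exist under (A1) alone, as in $\mathcal M_3$, and $\sigma_*$ does not govern their length.

The construction relies on the exchangeability of the observations. It would be interesting to know what replaces (2) when treatments are assigned adaptively.

## Appendix: Proofs

### A.1. Preliminaries

We use four standard facts.

**(P1) Minimax theorem** [Fan (1953)]. Let $X$ be compact and convex and let $Y$ be convex. If $F$ is affine in each argument and continuous in the first, then $\min_X\sup_YF=\sup_Y\min_XF$. We take $X$ to be the set of tests on $m$ observations, which is weak-$*$ compact in $L^\infty(\mu^m)$.

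**(P2) Mean central limit theorem** [Goldstein (2010)]. Let $\xi_i$ be independent and centered, with total variance $v^2>0$. The Wasserstein-1 distance between the law of $\sum\xi_i$ and $N(0,v^2)$ is at most $\sum E|\xi_i|^3/v^2$. In particular, it is at most $a$ when all $|\xi_i|\le a$, and this last bound is trivial if $v=0$.

**(P3) Symmetrization.** Given a statistic $S$, let $S'$ be its lower median over random permutations of the data and any auxiliary randomness. Then $S'$ is symmetric. By Markov's inequality, $\Pr(|S'-c|>x)\le2\Pr(|S-c|>x)$ for all $c$ and $x$.

**(P4) Diagonalization.** If $\lim_r\limsup_ne_{n,r}=0$ for nonnegative $e_{n,r}$, then $e_{n,r_n}\to0$ for every sequence $r_n\to\infty$ that grows slowly enough. For random remainders $R$, we apply this to $\sup_PE_P\min(|R|,1)$.

**Lemma A.1.** *Let $g$ be a symmetric test on $m\le n/2$ observations. Let $U$ be its average over all subsamples, and let $U_{-i}$ be the same average with $O_i$ deleted. Define*
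$$f(o)=\sqrt m\{E_Pg(o,O_2,\dots,O_m)-E_Pg\},\qquad\hat f_i=(n-1)(U-U_{-i})/\sqrt m.$$
*Then $|f|\le\sqrt m$, $\|f\|_P\le1/2$, and*
$$E_P\big\{\sqrt{n/m}\,(U-E_Pg)-\mathbb G_nf\big\}^2\le\frac mn,\qquad E_P\{\hat f_i-f(O_i)\}^2\le\frac{2m}n. \tag{6}$$
*For every $\delta>0$,*
$$\big\|f\,1\{|f|\le\delta\sqrt m\}\big\|_P\le I(E_Pg)+\sqrt{2\delta}. \tag{7}$$

*Proof.* Let $V_r$ be the variance of the order-$r$ part of the Hoeffding decomposition of $g$. Then $\sum_{r\ge1}V_r\le1/4$ and $V_1=\|f\|_P^2$. Put $\rho=m/n$. The order-$r$ part of $U$ has variance $p_rV_r$, where
$$p_r=\binom mr\Big/\binom nr\le\rho^r.$$
The order-one part is $\sqrt\rho\,\mathbb G_nf$. This gives the first inequality in (6).

The order-one part of $\hat f_i$ is $f(O_i)-n^{-1}\sum_lf(O_l)$. Since $U$ is the average of the $U_{-i}$, the order-$r$ part of $U-U_{-i}$ has variance equal to the difference of the two variances, namely $p_rV_r\,r/(n-r)$. Hence
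$$E_P\{\hat f_i-f(O_i)\}^2\le\frac1{4n}+2\sum_{r\ge2}r\rho^{r-1}V_r\le\frac1{4n}+\rho,$$
where we used $r\rho^{r-1}\le2\rho$ for $r\ge2$. This proves the second inequality.

For (7), let $f'$ be the truncated function. Then $\|f'\|_P^2=P(ff')=E_P[g\,\mathbb G_mf']$. By (P2), we can couple $\mathbb G_mf'$ with $vZ$, where $Z$ is standard normal and $0\le v\le\|f'\|_P$, so that their mean absolute difference is at most $2\delta$. Among $[0,1]$-valued variables with mean $u$, the covariance with $Z$ is maximized by $1\{Z>\Phi^{-1}(1-u)\}$, and the maximum is $I(u)$. Therefore
$$\|f'\|_P^2\le\|f'\|_P\,I(E_Pg)+2\delta,$$
which implies (7). ∎

The next lemma uses the inverse standard deviation weights of Luedtke and van der Laan (2016).

**Lemma A.2.** *Given an honest Wald procedure $(T_n,\hat\sigma_n)$, there are another one $(\bar T_n,\bar\sigma_n)$, integers $m_n\to\infty$, and numbers $\tau_n(P)$ bounded away from zero, such that*
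$$\bar\sigma_n=\tau_n(P)+o_u(1),\qquad\tau_n(P)\le E_P\hat\sigma_{m_n}.$$

*Proof.* Apply the procedure to $k$ disjoint blocks of size $m=\lfloor n/k\rfloor$. Denote the results by $(T^{(j)},1/\Gamma_j)$. Put $\bar T_n=\sum\Gamma_jT^{(j)}/\sum\Gamma_j$ and $\bar\sigma_n=k/\sum\Gamma_j$. Then
$$\frac{\sqrt{km}\{\bar T_n-\Psi(P)\}}{\bar\sigma_n}=k^{-1/2}\sum_j\Gamma_j\sqrt m\{T^{(j)}-\Psi(P)\}.$$
The Kolmogorov distance of the right side from $N(0,1)$ is at most $k$ times the error (1) at sample size $m$. Let $k\to\infty$ slowly. By Chebyshev's inequality, $\bar\sigma_n=1/E_P\Gamma_1+o_u(1)$. By Jensen's inequality, $1/E_P\Gamma_1\le E_P\hat\sigma_m$. ∎

### A.2. Proof of Lemma 7

Suppose $\tilde T$ exists. Choose $K$ so that $\sup_P\Pr_P(\sqrt n|\tilde T-\Psi(P)|\ge K/2)\le1/4$ for large $n$. Comparing $\tilde T$ with the midpoint between the two sets of parameter values gives (A1).

Conversely, assume (A1). By (P1), for all large $m$ and every $\psi$ there is a test on $m$ observations whose mean on $\{\Psi\ge\psi+K/\sqrt m\}$ exceeds its mean on $\{\Psi\le\psi\}$ by at least $1/2$. Average it over $\lfloor n/m\rfloor$ blocks and apply Hoeffding's inequality. This gives a decision between the two sets with errors at most $\exp(-\lfloor n/m\rfloor/8)$. For a gap $\Delta$ no larger than the range of $\Psi$, we may take $m\le C/\Delta^2$. The errors are then at most $2e^{-cn\Delta^2}$ for some $c>0$.

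We combine these decisions as in Birgé (2006). Consider the finitely many nonempty cells $\{a\le\sqrt n\Psi<a+1\}$, $a\in\mathbb Z$. Decide between each pair $a,a'$ with $|a-a'|\ge2$. Let $R_a$ be the largest $|a-a'|$ among the cells $a'$ that beat $a$, with $R_a=1$ if there are none. Let $\hat a$ minimize $R_a$.

If $a$ is the true cell, then $|\hat a-a|\le\max(R_a,R_{\hat a})=R_a$. For integers $x\ge1$,
$$\Pr_P(R_a>x)\le4\sum_{l\ge x}e^{-cl^2}.$$
Take $\tilde T=\hat a/\sqrt n$ and apply (P3). ∎

### A.3. Proof of Lemma 2

First hold $H$, $J$ and the $k_j$ fixed, with $k_1\ge4H^2$. By (T1), the limit superior there is at most $b\,\eta(b)$ for a nondecreasing function $\eta$ with $\eta(0+)=0$.

Fix $P$ and write $\Psi=\Psi(P)$ and $s_j=s_{m_j}(P)$. Let
$$\mathcal Z=\{z:\sqrt n|\psi_z-\Psi|\le2H\}.$$
This set has at most five elements. For $z\in\mathcal Z$ we have $P\in\mathcal S_{m_j}(\psi_z,b_j)$. On the event $\mathcal E=\{\sqrt n|\tilde T-\Psi|\le H\}$, both $\omega_z(\tilde T)$ and $\omega_z(\Psi)$ vanish outside $\mathcal Z$.

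Let $f_{jz}$ and $\hat f_{jz,i}$ be given by Lemma A.1 for the test $g_{m_j,b_j,\psi_z}$. Define
$$D_z=\frac1J\sum_j\frac{f_{jz}}{s_j},\qquad D=\sum_z\omega_z(\Psi)D_z,\qquad\hat D_i=\frac1J\sum_{j,z}\omega_z(\tilde T)\frac{\hat f_{jz,i}}{\hat s_j}.$$
Then $PD=0$, $\|D_z\|_P\le1/(2s_0)$ and $\|D\|_\infty\le\sqrt{n/k_1}/s_0$.

*Step 1: Linearity.* Let $T_{jz}$ be the term in braces in (3). By (6), (T1) and (T2), for $z\in\mathcal Z$,
$$\sqrt n(T_{jz}-\Psi)=\mathbb G_nf_{jz}/s_j+R_{jz}+o_u(1),$$
where
$$\limsup_n\sup_P\,(E_PR_{jz}^2)^{1/2}\le\{k_1^{-1/2}+2H\eta(b_1)\}/s_0.$$
Each $\omega_z$ is Lipschitz with constant $\sqrt n/H$. So, on $\mathcal E$,
$$\big|\sqrt n(T_n-\Psi)-\mathbb G_nD\big|\le\frac{\sqrt n|\tilde T-\Psi|}{H}\sum_{z\in\mathcal Z}|\mathbb G_nD_z|+\frac1J\sum_j\sum_{z\in\mathcal Z}|R_{jz}|+o_u(1). \tag{8}$$
Write $\|\cdot\|_n$ for the root mean square over $i=1,\dots,n$. In the same way, on $\mathcal E$,
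$$\|\hat D-D\|_n\le\frac{\sqrt n|\tilde T-\Psi|}{H}\sum_{z\in\mathcal Z}\|D_z\|_n+\frac1{Js_0}\sum_j\sum_{z\in\mathcal Z}\|\hat f_{jz}-f_{jz}\|_n+o_u(1). \tag{9}$$

The variables $|\mathbb G_nD_z|$ and $\|D_z\|_n$ have second moments at most $1/(4s_0^2)$. Thus taking $H$ large makes $\mathcal E$ likely and makes the first terms of (8) and (9) small in probability. This holds uniformly in $P$, $J$ and the $k_j$. Given $H$, taking $k_1$ large makes the second terms small, by the bound on $R_{jz}$ and by (6).

*Step 2: The variance.* Fix $\delta\in(0,1)$ and require $k_{j+1}\ge2\delta^{-4}k_j$. Fix $z\in\mathcal Z$ and write $f_{jz}=f_j'+f_j''$, where
$$f_j'=f_{jz}\,1\{|f_{jz}|\le\delta\sqrt{m_j}\}.$$

By (T1), the mean of $g_{m_j,b_j,\psi_z}$ is within $b_1\{1/s_0+\eta(b_1)\}+o(1)$ of $u_{m_j,b_j,\psi_z}(P)$. Combine this with (7), (T2) and the uniform continuity of $I$. For $k_1$ large and all large $n$,
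$$\|f_j'/s_j\|_P\le v_{m_j}(P)+2\sqrt\delta/s_0.$$

For the remaining parts, note that
$$P|f_i''|\le\frac{\|f_{iz}\|_P^2}{\delta\sqrt{m_i}}\le\frac1{4\delta\sqrt{m_i}}.$$
For $i<j$ and large $n$ we have $m_j/m_i\le\delta^4$. Therefore
$$P|f_i''f_j''|\le\sqrt{m_j}\,P|f_i''|\le\delta/4.$$
Since also $\|f_j''\|_P^2\le1/4$,
$$\Big\|\frac1J\sum_j\frac{f_j''}{s_j}\Big\|_P\le\frac{\sqrt{1/J+\delta}}{2s_0}.$$
The function $D$ is a convex combination of the $D_z$, so
$$\|D\|_P\le\max_jv_{m_j}(P)+\frac{4\sqrt\delta+\sqrt{1/J+\delta}}{2s_0}. \tag{10}$$

*Step 3: Choice of the constants.* Given $\varepsilon>0$, choose $H$ large. Then choose $\delta$ small and $J$ large, and finally choose $k_1$ large. For all large $n$, uniformly in $P$:

- the left sides of (8) and (9) are at most $\varepsilon$ with probability at least $1-\varepsilon$;
- $\|D\|_\infty\le\varepsilon\sqrt n$;
- the last term of (10) is at most $\varepsilon$.

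By (P4), let $\varepsilon\to0$ so slowly that these statements persist and $m_J\ge\sqrt n$. This gives (L1)–(L3) and the stated bound. ∎

### A.4. Proof of Theorem 1

**(i) ⇒ (ii).** Lemma 7 gives (A1). By Lemma A.2 and padding, there is an estimator $T_n'$ with uniform limit $N(0,\sigma^2)$. Uniformly over $\psi$ and $P\in\mathcal S_n(\psi,b)$,
$$\Pr_P(T_n'>\psi)=\frac12+\frac{\sqrt n\{\Psi(P)-\psi\}}{\sqrt{2\pi}\,\sigma}+O(b^3)+o(1).$$
Integrate against $\lambda_1-\lambda_0$. The left side becomes at most $d_n(\lambda_0,\lambda_1)$. Hence $\limsup_n\Omega_n(b,\sigma)=O(b^3)$, which gives (A2).

**(ii) ⇒ (iii).** Fix $\sigma'>\sigma$. Since $\Omega_m$ is nonincreasing in its second argument, $\limsup_m\Omega_m(b,\sigma')=o(b)$. Fix a nonempty slab $\mathcal S_m(\psi,b)$. For a test $g$, put
$$h_g(P)=\sqrt m\{\Psi(P)-\psi\}-\sqrt{2\pi}\,\sigma'E_Pg.$$
By (P1), with priors ranging over the slab,
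$$\min_g\sup_{\lambda_0,\lambda_1}\int h_g\,d(\lambda_1-\lambda_0)=\sup_{\lambda_0,\lambda_1}\min_g\int h_g\,d(\lambda_1-\lambda_0)\le\Omega_m(b,\sigma').$$
So for some test $g$, the function $h_g$ varies by at most $\Omega_m(b,\sigma')$ on the slab.

Conditions (T1) and (T2) now hold with known constants $u_{m,b,\psi}$, with $s_m=1/(\sqrt{2\pi}\,\sigma')$, and with $v_m=\sigma'$. The inequality in (T2) follows from $I\le1/\sqrt{2\pi}$. Apply Lemma 2, and let $\sigma'\downarrow\sigma$ using (P4).

**(iii) ⇒ (iv).** This step follows the idea of Klaassen (1987). Replace the vector $(\hat D_{m,i})_i$ by zero when its root mean square exceeds $\sigma+1$. This event has uniformly vanishing probability. Now $|\hat D_{m,i}|\le(\sigma+1)\sqrt m$.

By (L1), the left side of (L3) is bounded in $L^2$. Hence (L3) also holds in mean. Define
$$h(o)=\hat D_{m,m}(O_1,\dots,O_{m-1},o).$$
By exchangeability, $\sup_PE_P\|h-D_{m,P}\|_P^2\to0$.

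From an independent sample of size $m$, compute the linear estimator $T_m'$ and the empirical measure $P_m'$. Set $\hat S_{2m}=\hat S_{2m+1}=T_m'+h-P_m'h$. Then
$$P\hat S_{2m}-\Psi(P)=(P_m'-P)(D_{m,P}-h)+o_u(m^{-1/2})=o_u(m^{-1/2}).$$
The bounds on the range and the variance are inherited from $h$.

**(iv) ⇒ (i).** By (P4), choose $\ell_n\to\infty$ with $\ell_n/n\to0$ so slowly that $\sqrt n\{P\hat S_{\ell_n}-\Psi(P)\}=o_u(1)$. Average $\hat S_{\ell_n}(O_j)$ over $j>\ell_n$.

Conditionally on $\hat S_{\ell_n}$, the summands are i.i.d. with range $o(\sqrt n)$ and variance at most $\sigma^2+o_u(1)$. So (P2) applies, and the sample variance is uniformly consistent for the conditional variance. Padding, applied conditionally, yields the uniform limit $N(0,\sigma^2)$. ∎

### A.5. Proof of Theorem 3

Part (a), and the inequality "$\ge$" in (b), follow by applying Theorem 1 to each neighborhood.

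*Gluing.* Call $(a,q)$ *admissible* if $a$ is estimable and $\sigma_*(\{a>0\})<q<\infty$. Take finitely many admissible pairs $(a_i,q_i)$, ordered by increasing $q_i$, such that the sets $\{a_i>1/2\}$ cover $\mathcal M$. By Theorem 1, there is an estimator $T^{(i)}$ that is linear on $\{a_i>0\}$, with influence function $D^{(i)}$ of norm at most $q_i+o(1)$.

Let $\chi:\mathbb R\to[0,1]$ be continuous, equal to $0$ below $1/8$ and equal to $1$ above $1/4$. Define
$$\kappa_i=\chi(a_i)\prod_{j<i}\{1-\chi(a_j)\}.$$
Let $\hat\kappa_i$ be the same expression in symmetric, uniformly consistent estimators of the $a_j$. With probability tending to one uniformly, the $\hat\kappa_i$ sum to one, and $\hat\kappa_i=0$ whenever $a_i(P)\le0$.

It follows that $\sum\hat\kappa_iT^{(i)}$ is linear on all of $\mathcal M$. Its influence function is $\sum\kappa_i(P)D^{(i)}$, and its estimated influence values are $\sum\hat\kappa_i\hat D^{(i)}$. The norm of the influence function is at most $v(P)+o(1)$, where $v=\sum\kappa_iq_i$. The function $v$ is estimable and bounded away from zero, and
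$$v\le q_i\quad\text{on }\{a_i>1/2\}. \tag{11}$$

*Part (b).* For each rational $q$, the set $\{P:\sigma_*(P)<q\}$ is covered by sets $\{a>1/2\}$ with $(a,q)$ admissible. These sets are open in total variation, and $\mathcal M$ is separable in that metric. So countably many of them suffice.

List all the resulting pairs as $(a_i,q_i)$, $i\ge1$. Add the pair $a_0\equiv1$, $q_0=\sigma_*(\mathcal M)+1$. Glue the pairs with $i\le r$, and let $r\to\infty$ slowly by (P4). The norms stay below $q_0+o(1)$, so the resulting estimator is linear. By (11), for each fixed $i$ the norms are at most $q_i+o(1)$ uniformly on the neighborhood $\{a_i>1/2\}$. This proves "$\le$".

For the last assertion, keep $r$ fixed and large enough that $v(P_0)<\sigma_*(P_0)+\varepsilon$, and pad to $v$.

*Part (c).* Clearly $\sigma_*(\mathcal M)\ge\sup_P\sigma_*(P)$. Suppose every $\sigma_*(P)$ is finite. For each $P$, choose an admissible pair with $a(P)=1$ and $q=\sigma_*(P)+\varepsilon$. Extract a finite subcover, glue, and apply Theorem 1. ∎

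### A.6. Proof of Theorem 4

*Part (a).* Let $\gamma$ be a smooth, compactly supported function, and put
$$G_{m,\gamma}(\psi)=\int\gamma(t)\,\phi_m(\psi-t/\sqrt m)\,dt.$$
This statistic is bounded, and it is Lipschitz in $\psi$ with constant $\sqrt m\int|\gamma'|$.

Take $m=\lfloor\sqrt n\rfloor$ and average $G_{m,\gamma}(\tilde T)$ over $m$ disjoint blocks of size $m$. Replacing $\tilde T$ by $\Psi(P)$ changes the average by $o_u(1)$. Hence $P\mapsto\int\gamma\beta_P$ is estimable.

Now let $\gamma$ be a probability density, so that $G_{m,\gamma}(\psi)$ is a test. Put
$$B_P(x)=\int\gamma(t)\beta_P(x+t)\,dt.$$
The first two derivatives of $B_P$ are bounded uniformly in $P$. With $x=\sqrt m\{\Psi(P)-\psi\}$ and $|x|\le b\le1$, we have uniformly
$$E_PG_{m,\gamma}(\psi)=B_P(x)+o(1)=B_P(0)+B_P'(0)x+O(b^2)+o(1).$$
Both $u(P)=B_P(0)$ and $s(P)=B_P'(0)=-\int\gamma'\beta_P$ are estimable.

Suppose $s(P_0)\ne0$ and let $\varepsilon>0$. On a neighborhood of $P_0$, conditions (T1) and (T2) hold with $v_m=I(u(P_0))/|s(P_0)|+\varepsilon$. Lemma 2 and Theorem 1 give
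$$\sigma_*(P_0)\le I(u(P_0))/|s(P_0)|.$$
Applying this to translates of $\gamma$, we obtain
$$|B_{P_0}'(x)|\le I(B_{P_0}(x))/\sigma_*(P_0)\qquad\text{for all }x.$$

Because $(\Phi^{-1})'=1/I$, the function $\Phi^{-1}\circ B_{P_0}$ is $1/\sigma_*(P_0)$-Lipschitz on any interval where it is finite. It is therefore finite everywhere, unless $B_{P_0}$ is identically $0$ or identically $1$. In every case (4) holds with $B_{P_0}$ in place of $\beta_{P_0}$.

Finally, let the support of $\gamma$ shrink to $0$ from the left. Left-continuity gives $B_{P_0}\to\beta_{P_0}$ pointwise, which proves (4).

*Part (b).* Tightness and Lemma 7 give (A1). The tests $\phi_n(\psi)=1\{T_n>\psi\}$ satisfy the hypothesis of (a) with $\beta_P(h)=1-F_P(-h)$. Indeed, the $L^1[-R,R]$ distance between two distribution functions is at most a constant times their bounded Lipschitz distance.

Here $s(P)=\int\gamma(-x)\,dF_P(x)$. By tightness, we can choose $\gamma$ so that $s$ is bounded away from zero on all of $\mathcal M$. Lemma 2 and Theorem 1 then give $\sigma_*(\mathcal M)<\infty$.

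If $\sigma_*(P)>0$, then (4) shows that $\Phi^{-1}\circ F_P$ is $1/\sigma_*(P)$-Lipschitz, which implies (5). If $\sigma_*(P)=0$, then (5) is trivial. ∎

### A.7. Proofs of Corollaries 5 and 6

For Corollary 5, take $(\bar T_m,\bar\sigma_m)$ and $\tau_m$ from Lemma A.2. The tests $1\{\bar T_m>\psi\}$ satisfy (T1) and (T2) with
$$u=1/2,\qquad s_m=1/(\sqrt{2\pi}\,\tau_m),\qquad v_m=\tau_m.$$
Condition (A1) holds by Lemma 7, so Lemma 2 gives the result.

For Corollary 6, let $e_n(P)$ denote the inner supremum in (1). If (a) holds, apply Theorem 1 to the submodels $\{P:e_n(P)\le j\varepsilon_n\text{ for all }n\}$. These increase to $\mathcal M$ as $j\to\infty$.

If (b) holds, Theorem 1 gives an estimator with uniform limit $N(0,\sigma^2)$ on the $j$th submodel. Choose $j=j_n\to\infty$ by (P4). Let $\varepsilon_n$ be $1/n$ plus the largest error on the $j_n$th submodel. Every $P$ eventually belongs to that submodel, so (a) holds. ∎

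### A.8. Proofs of Lemma 8 and Theorem 9

*Lemma 8.* Fix a neighborhood of $P_0$ and $t>0$. For large $n$, it contains $P_{\pm t/\sqrt n}$. These laws lie with $P_0$ in a slab of half-width $b=t(1+|\dot\psi_+|+|\dot\psi_-|)$.

Put $c=\|S\|_{P_0}$. By local asymptotic normality, the two likelihood ratios with respect to $P_0^n$ converge jointly in distribution to $\exp(\pm tcZ-t^2c^2/2)$. The limits have mean one, so the ratios are uniformly integrable and the singular parts vanish asymptotically.

For point masses at $P_0$ and $P_{t/\sqrt n}$,
$$d_n\to2\Phi(tc/2)-1\le tc/\sqrt{2\pi}.$$
Hence $\limsup_n\Omega_n(b,\sigma)\ge t(|\dot\psi_+|-\sigma c)$. This proves the first claim.

Next compare the point mass at $P_0$ with the uniform prior on $P_{\pm t/\sqrt n}$. Now
$$d_n\to\tfrac12E\big|e^{-t^2c^2/2}\cosh(tcZ)-1\big|=O(t^2).$$
Hence, for every $\sigma$,
$$\limsup_n\Omega_n(b,\sigma)\ge t|\dot\psi_+-\dot\psi_-|/2-O(t^2).$$
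This is not $o(b)$ when the derivatives differ. ∎

*Theorem 9.* In all three models, $\Psi$ is the larger of the two arm means. So (A1) holds by Lemma 7.

Along any path through $P_0$ that is differentiable in quadratic mean, $E\bar Q_b(W)^2=O(t^2)$. Since $|\bar Q_b|\le4\bar Q_b^2$,
$$\Psi(P_t)=E_{P_t}Y+\tfrac12E|\bar Q_b(W)|=E_{P_t}Y+O(t^2).$$
Thus $Y-1/2$ is a gradient. It is canonical because it is proportional to the score of the path $\bar Q\equiv1/2+t$. By Lemma 8, this path also gives $\sigma_*(P_0)\ge1/2$.

For the upper bounds we use Theorem 1(iv). In $\mathcal M_1$, the set $\{\bar Q_b\equiv0\}$ is a neighborhood of $P_0$. On it, the score $Y$ is unbiased with variance at most $1/4$. In $\mathcal M_2$, the score $1/2+2A(Y-1/2)$ is unbiased with variance at most $1/2$.

For the remaining lower bounds, let $Q_x$ be the law with $\bar Q(0,\cdot)\equiv1/2$ and $\bar Q(1,\cdot)\equiv1/2+x$. This path leaves the models. Its score is $4A(Y-1/2)$, which has norm $\sqrt2$. We imitate it by priors inside the models.

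Split $[0,1]$ into $N$ equal cells, and mark each independently with probability $p=4t/\sqrt n$. Set $\bar Q(1,\cdot)=1/2\pm1/4$ on the marked cells, and set $\bar Q=1/2$ otherwise. This defines a prior $\lambda_+$ on $\mathcal M_2$ and a prior $\lambda_-$ on $\mathcal M_3$.

On the event that no two covariates share a cell, the two mixtures agree with $Q_{\pm t/\sqrt n}^n$. They are therefore within $n^2/N$ of these laws in total variation. Take $N=N_n$ very large, and condition on the marked fraction lying within $p/n$ of $p$. This changes the mixtures by $o(1)$.

The conditioned priors are supported within total variation distance $O(n^{-1/2})$ of $P_0$. Uniformly on their supports, $\sqrt n(\Psi-1/2)$ tends to $t$ under $\lambda_+$ and equals $0$ under $\lambda_-$.

The proof of Lemma 8 now applies with $\lambda_\pm$ in place of $P_{\pm t/\sqrt n}$, and with $c=\sqrt2$, $\dot\psi_+=1$ and $\dot\psi_-=0$. Its first comparison gives $\sigma_*(P_0)\ge1/\sqrt2$ in $\mathcal M_2$. Its second comparison gives $\sigma_*(P_0)=\infty$ in $\mathcal M_3$. ∎

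### A.9. Failure of the convolution theorem

Let $\mathcal M=\{N(\theta,1):\theta=0\text{ or }\theta=1/j!\text{ for some }j\ge1\}$ and $\Psi=\theta$. The sample mean gives $\sigma_*\le1$. Point masses at $0$ and $1/j!$, with $n=\lfloor(t\,j!)^2\rfloor$ and $t$ small, show that $\sigma_*(N(0,1))=1$.

Let $F(x)=1/(1+e^{-x/2})$. Then $F'=F(1-F)/2\le I(F)$, and the location family of $F$ has monotone likelihood ratio. So, for every $h$ and at every level, the best test between $F$ and $F(\cdot-h)$ is no more powerful than the best test between $N(0,1)$ and $N(h,1)$. By the comparison theorem for dichotomies [Blackwell (1953)], some Markov kernel maps the normal pair to the logistic pair.

Given $n$, choose $j$ with $j!/\sqrt j\le\sqrt n<j!\sqrt{j+1}$. Round the sample mean $\bar O_n$ to the nearest parameter value.

- If the result exceeds $1/j!$, report it plus $n^{-1/2}$ times independent noise with law $F$.
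- Otherwise, apply the kernel for $h=\sqrt n/j!$ to $\sqrt n\,\bar O_n$, and report the output divided by $\sqrt n$.

With probability tending to one uniformly, the first case occurs exactly when $\theta>1/j!$, and the rounding then recovers $\theta$. All $\theta<1/j!$ satisfy $\sqrt n\,\theta\le(j+1)^{-1/2}\to0$. The estimator therefore has uniform limit law $F$. The characteristic function of $F$ decays only exponentially, so $F$ has no nondegenerate normal convolution factor. ∎
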